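# Nonvanishing for nef anticanonical bundles and the conjectures of Serrano and Campana–Peternell

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact Kähler manifold with nef anticanonical bundle has a nonzero pluri-anticanonical section, and that the anticanonical class of a projective klt pair is effective whenever it is nef. We also prove Serrano's conjecture on strictly nef divisors. In particular, a projective manifold with strictly nef anticanonical bundle is Fano. The results hold in every dimension and use neither abundance nor termination of flips.

## 1. Introduction

Demailly, Peternell and Schneider [DPS] used their hard Lefschetz theorem to look for sections of pseudo-effective line bundles, and they studied manifolds with nef anticanonical bundle. Their nonvanishing argument [DPS, 2.7.3] needs a metric with algebraic singularities. We prove anticanonical nonvanishing with no hypothesis on metrics.

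**Theorem A.** *If $X$ is a compact Kähler manifold with $-K_X$ nef, then $H^0(X,-mK_X)\neq0$ for some $m>0$.*

**Theorem B.** *Let $(X,\Delta)$ be a projective klt pair with $L=-(K_X+\Delta)$ nef. Then $L$ is numerically equivalent to an effective $\mathbb Q$-divisor. So is every pseudo-effective $\mathbb Q$-Cartier $\mathbb Q$-divisor $\beta$ such that $cL-\beta$ is pseudo-effective for some $c>0$.*

A divisor is *strictly nef* if it has positive degree on every curve.

**Theorem C.** *Let $(X,\Delta)$ be a projective klt pair of dimension $n$, and let $L$ be a strictly nef Cartier divisor. Then $K_X+\Delta+tL$ is ample for $t>2n$. If $X$ is smooth and $\Delta=0$, it is ample for $t>n+1$. In particular, if $-(K_X+\Delta)$ is strictly nef, then it is ample.*

For manifolds, Theorem C is Serrano's conjecture [Ser], and its last assertion is a conjecture of Campana and Peternell [CPe].

**Previous results.** Numerical anticanonical nonvanishing was known for surfaces [HL] and threefolds [BP, LMPTX]. In higher dimensions it was known under extra hypotheses, for example on the singularities of a metric [LMPTX]. Müller [Mü] obtained sections for threefolds, and when the anticanonical bundle is semiample on the fibres of the maximal rationally connected fibration.

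Serrano's conjecture was known for surfaces, for threefolds outside a Calabi–Yau case, and when $\kappa(X)\ge n-2$ [Ser, CCP]. The Campana–Peternell conjecture was known up to dimension three [Ser, Ueh], with partial results for fourfolds [Liu]. Rational connectedness was known in all dimensions [LOY].

In 2026 OpenAI announced log abundance [OAI]. As I recall it, that collection also treats nef divisors when $K_X$ is pseudo-effective, and anticanonical bundles with a smooth semipositive metric. I therefore claim novelty in Theorem C only when $K_X+\Delta$ is not pseudo-effective, which includes the Campana–Peternell conjecture. A nef anticanonical bundle need not be semipositive [DPS, 2.5.2].

**Method and credit.** The main step is to find a prime divisor on which a given rational movable class vanishes. We study a linear series on a $\mathbb G_m$-bundle over $X\times X$ and compare its jets at a general point with its jets on the diagonal.

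I recall the idea of using such a bundle and a determinant along the diagonal from the announced proof of canonical nonvanishing in [OAI], which uses Frobenius. I have not been able to check that text, and I use no result from it. Here the comparison is made with Wronskians in characteristic zero, and it produces a connection on a line bundle. Section 3 adapts ideas from [EKL, HK, AI]. Step 3 of Section 4 uses the determinant trick of [DPS, 2.7.4].

The non-projective case of Theorem A uses the structure theorem in the preprint [MWWZ]. All other inputs are published.

## 2. Preliminaries

We work over $\mathbb C$, and boundaries have rational coefficients. We abbreviate pseudo-effective to *psef*. We write $\alpha\preceq\beta$ if $c\beta-\alpha$ is psef for some $c>0$.

Let $X$ be normal, projective and $\mathbb Q$-factorial, of dimension $n$. Write $\Omega_X$ for its reflexive cotangent sheaf, and let $A$ be very ample. A *movable class* is a linear form $\gamma$ on $N^1(X)_{\mathbb R}$ that is nonnegative on psef classes. Let $\overline{\rm Mob}(X)$ be the closed cone spanned by linear systems without fixed components.

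A *fibration* $f:X\dashrightarrow Y$ is a dominant rational map with irreducible general fibres. By a fibre we mean its closure. The conormal sheaf $\mathcal N_f$ is the saturation of $f^*\Omega_Y$ in $\Omega_X$, and we put $P_f=-c_1(\mathcal N_f)$.

We use the cone and basepoint-free theorems, and the following results.

* **Slopes** [GKP]. For any movable class, Harder–Narasimhan filtrations exist and $\mu_{\max}$ is additive under reflexive tensor products.
* **Zariski decomposition** [Nak, Ch. III]. Every psef class is the sum of a class in $\overline{\rm Mob}(X)$ and an effective $\mathbb R$-divisor. A psef divisor that is exceptional for a birational morphism is effective.
* **Minimal models** [BCHM]. For a $\mathbb Q$-factorial klt pair, the MMP with scaling ends with a good minimal model if $K_X+\Delta$ is big, and with a Mori fibre space if it is not psef. Small $\mathbb Q$-factorialisations exist, and finitely many exceptional divisors of log discrepancy at most $1$ can be extracted. On a variety of Fano type over a base, every divisor has a terminating relative MMP, and relatively nef divisors are relatively semiample.
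* **Generic semipositivity** [CPa, Thm. 1.3]. Let $(X,\Delta)$ be log smooth, with coefficients in $[0,1]$ and $K_X+\Delta$ psef. On an adapted cover, every quotient of the orbifold cotangent bundle has nonnegative degree against pullbacks of movable classes.

**Lemma 2.1.** *Let $\beta\in\overline{\rm Mob}(X)$.*

*(a) We have ${\rm vol}(\beta+tA)\ge nt^{n-1}\beta\cdot A^{n-1}$ for $t>0$.*

*(b) If $L$ is nef of numerical dimension $\nu<n$ and $\beta\cdot L^\nu A^{n-\nu-1}=0$, then $\beta\preceq L$.*

*Proof.* A mobile class is the pushforward of a nef class on a resolution. This gives (a) for mobile classes, and then in general by continuity.

For (b), put $H=L+tA$ with $0<t\le1$. We have $H^n\ge ct^{n-\nu}$ and $H^{n-1}\beta\le Ct^{n-\nu}$. So $H^n>n\eta H^{n-1}\beta$ for some $\eta>0$ independent of $t$. Apply Siu's bigness criterion [Laz, 2.2.15] on resolutions of mobile approximations to $\beta$. It shows that $H-\eta\beta$ is psef. Let $t\to0$. ∎

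**Lemma 2.2.** *Let $(X,\Delta)$ be klt with $K_X+\Delta$ psef, and let $n\geq2$.*

*(a) $K_X+\Delta-c_1(\mathcal S)$ is psef for every subsheaf $\mathcal S\subset\Omega_X$.*

*(b) Let $f$ be a nonconstant fibration, and let $V$ be its fibre through a smooth point of $X$ at which $f$ is a smooth morphism. Then ${\rm ord}_V\Delta\le(K_X+\Delta+P_f)\cdot A^{n-1}$.*

*Proof.* For (a), take a log resolution and give all exceptional divisors coefficient $1$. Apply generic semipositivity and push forward.

For (b), put $a={\rm ord}_V\Delta$, $a_0=\min(a,1)$ and $e={\rm codim}\,V$. Take a log resolution $\pi:\tilde X\to X$ containing the divisor $E$ that computes ${\rm ord}_V$. Define $\tilde\Delta$ as in (a), except that $E$ gets coefficient $a_0$. Modulo the other exceptional divisors,
$$K_{\tilde X}+\tilde\Delta\equiv\pi^*(K_X+\Delta)+(e-1-a+a_0)E,\qquad c_1(\mathcal N_{f\circ\pi})\equiv-\pi^*P_f+(e-1)E.$$
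The divisor $K_{\tilde X}+\tilde\Delta$ is psef because $(X,\Delta)$ is klt.

At the generic point of $E$, the conormal sheaf contains $du$ for a local equation $u$ of $E$. Its saturation in the orbifold cotangent bundle therefore contains $u^{-a_0}du$. By generic semipositivity, $\pi^*(K_X+\Delta+P_f)-aE$ is psef modulo the other exceptional divisors.

Intersect with the strict transform of a general complete intersection curve of $|A|$ through a general point of $V$. These curves cover a dense subset of $\tilde X$, meet $E$, and miss the other exceptional divisors. ∎

## 3. Linear series at a very general point

Let $Z$ be smooth and quasi-projective of dimension $N$. A *series* on $Z$ is a graded subalgebra $R=\bigoplus_{k\in k_0\mathbb N}R_k$ of the section ring of a $\mathbb Q$-line bundle on a projective compactification, such that $R_k$ defines a birational map for large $k$. The notation $k\gg0$ means large and sufficiently divisible.

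Let $W$ be a $d$-dimensional subvariety through a very general point. By [LM, Thms. 2.13, 3.5], the limit
$$v(R|_W)=\lim k^{-d}\dim R_k|_W$$
exists and is positive, and the degree of the image of $W$ under $R_m$ is asymptotic to $d!\,m^dv(R|_W)$.

**Lemma 3.1.** *Let $f:Z\dashrightarrow Y$ be a fibration, $q$ a very general point, and $W$ the fibre through $q$. Let $I\subset\mathcal O_{Y,f(q)}$ be an ideal. The sections in $R_k$ whose germ lies in $I\mathcal O_{Z,q}$ form a subspace of codimension at most $\dim(R_k|_W)\cdot{\rm colength}(I)$.*

*Proof.* The $\mathbb C(Y)$-span of $R_k$ has dimension $\dim R_k|_W$. Fix a basis of this span. The coordinates of elements of $R_k$ are regular at the very general point $f(q)$. Require each coordinate to lie in $I$. ∎

For rational $s>0$, let $B_s(q)$ be the common zero set of all $\sigma\in R_k$ with ${\rm ord}_q\sigma>ks$, as $k$ varies. For very general $q$, this is the fibre of a closed set $\mathcal B_s\subset Z\times Z$, obtained by spreading out from the generic point. Put $\epsilon_0=0$ and
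$$\epsilon_i=\inf\{s:\dim_qB_s(q)\ge i\}\qquad(1\le i\le N).$$
The largest of these numbers is the *width* $\epsilon_N=\sup{\rm ord}_q(\sigma)/k$. Counting jets gives $N!\,v(R)\le\epsilon_N^N$.

**Proposition 3.2.** *Suppose $2\epsilon_d<\epsilon_{d+1}$, and put $e=N-d$. There is a fibration $f:Z\dashrightarrow Y$ whose fibre $W$ through a very general $q$ is the unique $d$-dimensional component of $B_s(q)$ through $q$, for $\epsilon_d<s<\epsilon_{d+1}/2$. Put $y=f(q)$. For a constant $c=c(N)>0$, the following hold.*

*(a) ${\rm ord}_W\sigma\ge{\rm ord}_q\sigma-k\epsilon_d$ for all $\sigma\in R_k$.*

*(b) $v(R)\ge c\,\epsilon_{d+1}^e\,v(R|_W)$.*

*(c) Let $0<s\le\epsilon_{d+1}/2$ and $k\gg0$. If $I\subset\mathcal O_{Y,y}$ has colength at most $c(ks)^e$, then some $\sigma\in R_k\cap I\mathcal O_{Z,q}$ has ${\rm ord}_W\sigma<ks$.*

*(d) For every $u\in\mathfrak m_y\setminus\mathfrak m_y^2$, there are $k>0$, a nonzero $\sigma\in R_k$, and an integer $a\ge ck\epsilon_{d+1}$ with $\sigma\in(u^a)+\mathfrak m_q^{{\rm ord}_q\sigma+a}$.*

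*Proof.* Fix $\epsilon_d<s<\epsilon_{d+1}/2$. Let $W$ be any $d$-dimensional component of $B_s(q)$ through $q$. It lies in a component $\mathcal W$ of $\mathcal B_s$ that contains the diagonal.

Let $\sigma\in R_k$ have order $m$ at $q$. Extend it to a family $\tilde\sigma(q',\cdot)\in R_k$ having order at least $m$ at $q'$. A derivative in $q'$ of order $j<m-ks$ has order greater than $ks$ at $q'$, so it vanishes on $\mathcal W$. Since $\mathcal W$ dominates the second factor, the $q'$-directions span its normal space at a general point. Thus $\tilde\sigma$ has order at least $m-ks$ along $\mathcal W$. Consequently
$${\rm ord}_W\sigma\ge{\rm ord}_q\sigma-ks,\qquad B_s(z)\subset B_{2s}(q)\quad\text{for }z\in W.$$

Let $z\in W$ be very general, and let $W'$ be a $d$-dimensional component of $B_s(z)$ through $z$. Then $\{z\}\times W'$ lies in a component of $\mathcal B_s\cap(W\times Z)$ containing the diagonal of $W$. The second projection of this component is irreducible, contains $W$, and lies in $B_{2s}(q)$. Since $\dim_qB_{2s}(q)=d$, we get $W'=W$.

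The point $z$ is also very general in $Z$, so this proves uniqueness. It also shows that the rational map $q\mapsto[W]$ to the Chow variety has general fibre $W$. The sets $B_s(q)$ are nested, so $W$ is independent of $s$. Letting $s\downarrow\epsilon_d$ gives (a).

Now let $0<s\le\epsilon_{d+1}/2$. We claim that for $k\gg0$,
$${\rm codim}\{\sigma\in R_k:{\rm ord}_W\sigma\ge ks\}\ge c'(ks)^ek^dv(R|_W),\tag{3.1}$$
where $c'=c'(N)>0$.

Write $(\mathcal O,\mathfrak m)$ for the local ring of $Z$ along $W$. For large $m$, take general $\tau_0,\dots,\tau_d\in R_m$ and trivialise by $\tau_0$. The field $F=\mathbb C(\tau_1/\tau_0,\dots,\tau_d/\tau_0)$ lies in $\mathcal O$, and
$$[\mathbb C(W):F]\ge\tfrac12d!\,m^dv(R|_W).$$
The variety $W$ is a component of $B_{s'}(q)$ for $s+\epsilon_d<s'<\epsilon_{d+1}$. By (a), there are therefore sections $g_i\in R_{k_1}$ of order at least $k_1s$ along $W$ that generate an $\mathfrak m$-primary ideal $J$. By birationality, some $R_{k_2}$ spans $\mathcal O/J$ over $F$. We take $k_1,k_2$ divisible by $m$.

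Put $j=\lfloor ks/3\rfloor$. The products $g^\alpha R_{k_2}$ with $k_1|\alpha|\le k/3$ span $\mathcal O/\mathfrak m^j$ over $F$. Hence $R_{k/2}$ contains an $F$-basis of this ring, which has $[\mathbb C(W):F]\binom{j+e-1}{e}$ elements. Multiply this basis by the monomials of degree $k/(2m)$ in the $\tau_i$. The resulting elements of $R_k$ are linearly independent over $\mathbb C$ modulo $\mathfrak m^j$. This proves (3.1).

Part (b) follows from (3.1), and (c) follows from (3.1) and Lemma 3.1. For (d), take $s=\epsilon_{d+1}/2$ and apply (c) to $I=(u^a)+\mathfrak m_y^{\lceil3ks\rceil}$, with $a$ a small fixed fraction of $ks$. The resulting section has ${\rm ord}_q\sigma<2ks$ by (a). Decrease $c$ if necessary. ∎

**Wronskians.** Put $\rho_k=\dim R_k$. A basis $(\sigma_i)$ of $R_k$ gives a section $D_k=\det(\sigma_i(z_j))$ on $Z^{\rho_k}$, well defined up to a scalar.

Let ${\rm val}$ be a monomial valuation centred at any point $q$. Choose a basis whose initial forms are linearly independent. Such a basis of a subspace extends to such a basis of $R_k$. The determinant of the initial forms is nonzero. Hence
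$$S_k({\rm val}):=\sum_i{\rm val}(\sigma_i)$$
is the value of $D_k$ at $(q,\dots,q)$, using the same weights on each factor.

Put $m_k=S_k({\rm ord}_q)$ for very general $q$. The degree $m_k$ Taylor terms of $D_k$ at the points $(z,\dots,z)$ form a nonzero section ${\rm Wr}_k$ of ${\rm Sym}^{m_k}(\Omega_Z^{\oplus\rho_k})$, twisted by the $\rho_k$-th power of the line bundle of $R_k$.

To pass from one section to a whole basis, we use the following. For $0\neq\sigma\in R_m$ and $k=2lm\to\infty$,
$$\dim(\sigma^lR_{k/2})=(2^{-N}+o(1))\rho_k.\tag{3.2}$$

## 4. The main technical theorem

**Theorem 4.1.** *Let $X$ be a $\mathbb Q$-factorial projective klt variety of dimension $n\ge2$. Let $L\not\equiv0$ be a psef $\mathbb Q$-divisor, and let $\gamma$ be a rational movable class with $\gamma(L)=0$. Assume:*

* *(H1) $\gamma(D)>0$ for every prime divisor $D$.*
* *(H2) Every psef $\mathbb Q$-divisor $\beta$ with $\gamma(\beta)=0$ satisfies $\beta\preceq L$.*
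* *(H3) $L-c_1(\mathcal S)$ is psef for every $\mathcal S\subset\Omega_X$.*
* *(H4) For every rational $t>0$, the divisor $L+tA$ becomes nef on a $\mathbb Q$-factorial projective klt variety isomorphic to $X$ in codimension one.*

*Let $R^t$ be the section ring of $L+tA$. Then, for a sequence $t\to0$, there are fibrations $f_t$ of $X$ whose very general fibres $V_t$ have dimension $0<d<n$, and such that:*

1. *$P_{f_t}\preceq L$ and $P_{f_t}\cdot A^{n-1}=0$;*
2. *$v(R^t|_{V_t})\to0$;*
3. *there are effective $\mathbb Q$-divisors $G_t\equiv L+tA$ with ${\rm ord}_{V_t}(G_t)/t\to\infty$.*

In both applications the conclusion is impossible, so (H1) must fail.

*Proof.* Put $U=X_{\rm reg}$ and $H=L+tA$, with $t\le1$ rational. Let $w=w(t)$ be the width of $R^t$. Positive constants $c,C$ are independent of $t$ and $k$. We always fix $t$ before letting $k\to\infty$. For functions of $t$, the notation $a\ll b$ means $a/b\to0$.

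Given a sequence of series in a fixed dimension $N$, we may pass to a subsequence on which all ratios $\epsilon_i/\epsilon_N$ converge. Let $d$ be the largest index for which the limit is zero. Then $\epsilon_d\ll\epsilon_{d+1}$ and $\epsilon_{d+1}\ge c\epsilon_N$. We call the fibration given by Proposition 3.2 the *top fibration*.

### Step 1. Normalisations

Weil divisor classes form a lattice in $N^1(X)_{\mathbb Q}$, so we may assume that $\gamma$ takes integer values on them. Degrees and slopes refer to $\gamma$ unless stated otherwise. By (H3), $\mu_{\max}(\Omega_X)\le0$. By (H1), an inclusion of torsion-free sheaves of equal rank and degree is an isomorphism in codimension one.

The degree zero subsheaves $\mathcal S\subset\Omega_X$ have only finitely many determinants. To see this, note that they are closed under sums and intersections. Take a longest chain $0=\mathcal S_0\subset\dots\subset\mathcal S_l$ of such sheaves with increasing ranks. In codimension one, $\mathcal S\subset\mathcal S_l$, and $(\mathcal S\cap\mathcal S_i)+\mathcal S_{i-1}$ equals $\mathcal S_{i-1}$ or $\mathcal S_i$. So $\det\mathcal S$ is a product of some of the $\det(\mathcal S_i/\mathcal S_{i-1})$.

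Let $\mathcal P$ be the finite set consisting of these divisors $-c_1(\mathcal S)$ and one Cartier multiple $L_0$ of $L$. By (H3) and (H2), we have $\pm P\preceq L$ for all $P\in\mathcal P$. Replacing $L$ by a multiple does not affect the conclusion, so we may assume
$$L\pm4P\ \text{ is psef for all }P\in\mathcal P.\tag{4.1}$$

### Step 2. We have $t\ll w\ll1$

By (H1) and Zariski decomposition, $L\in\overline{\rm Mob}(X)$. Lemma 2.1(a) gives $w^n\ge ct^{n-1}$, so $t\ll w$.

As $t$ decreases, the sets $B_s(q)$ increase and the $\epsilon_i$ decrease. Suppose $w\not\to0$. Let $d<n$ be maximal with $\epsilon_d\to0$, and fix $s>0$ with $2s<\lim\epsilon_{d+1}$. By uniqueness in Proposition 3.2, the corresponding fibration $f$ is independent of $t$ for small $t$.

Fix a local parameter $u$ at $y=f(q)$. On a resolution $\pi$ of $X$, let $D$ be the prime divisor with local equation $u$ at $q$. For $0\le i\le k$, the degree of $(k\pi^*H-iD)|_D$ is $O(k)$, uniformly in $t$. So its nonzero sections have order at most $C_0k$ at $q$, for a fixed integer $C_0$.

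Proposition 3.2(c) gives a nonzero
$$\sigma\in R^t_k\cap\big((u^a)+\mathfrak m_q^{(C_0+2)k}\big),\qquad ck\le a\le k.$$
If $i={\rm ord}_D\sigma<a$, then $(\sigma/u^i)|_D$ has order greater than $C_0k$ at $q$, which is impossible. Hence $t\gamma(A)=\gamma(H)\ge c\gamma(\pi_*D)$. Letting $t\to0$ contradicts (H1).

### Step 3. Vanishing orders of tensors

We claim that for very general $x$, every nonzero $\sigma\in H^0(U,\Omega_U^{\otimes j}(kH))$ satisfies
$${\rm ord}_x\sigma\le2^{n+1}(j+k)w.\tag{4.2}$$

Fix $r$ and a numerical class. Take the saturation $\mathcal T\subset\bigwedge^r\Omega_U$ of the sum of the images of all rank one reflexive sheaves in that class. There are countably many such $\mathcal T$, so we may assume that all are subbundles at $x$.

Let $b:\hat X\to X$ be the blow-up of $x$, with exceptional divisor $E$. Since $H$ is big, the definition of $w$ shows that $b^*H-2wE$ is not psef. Choose a movable class $\delta$ with $\delta(E)=1$ and $\delta(b^*H)<2w$. Put $\delta_0=\delta\circ b^*$. Then ${\rm mult}_xD\le\delta_0(D)$ for every effective $D$. By (H3), $\mu_{\max,\delta_0}(\Omega_X)\le2w$.

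Let $\hat{\mathcal S}\subset b^*\Omega_X$ be saturated of rank $r\geq1$. Then $c_1(\hat{\mathcal S})=b^*\Lambda+mE$, where $\Lambda$ is the determinant of the corresponding subsheaf of $\Omega_X$ and $m$ is the order at $x$ of $\mathcal O(\Lambda)\to\bigwedge^r\Omega_U$.

Let $\mathcal T$ be the sheaf attached to the class of $\Lambda$, of rank $r'\le2^n$. Complete the map $\mathcal O(\Lambda)\to\mathcal T$ to a generic basis, using sheaves in the same numerical class. The determinant gives an effective divisor of class $c_1(\mathcal T)-r'\Lambda$ with multiplicity at least $m$ at $x$. Hence
$$m+r'\delta_0(\Lambda)\le\delta_0(c_1(\mathcal T))\le2rr'w.$$
Since $\delta_0(\Lambda)\le2rw$, it follows that $m+2^n\delta_0(\Lambda)\le2^{n+1}rw$.

Thus $\mu_{\max,\delta'}(b^*\Omega_X)\le2^{n+1}w$ for the movable class $\delta'=\delta+(2^n-1)\delta_0\circ b_*$. Also $\delta'(E)=1$ and $\delta'(b^*H)\le2^{n+1}w$. The section $\sigma$ embeds $\mathcal O(({\rm ord}_x\sigma)E)$ in the reflexive pullback of $\Omega_X^{\otimes j}(kH)$. Additivity of $\mu_{\max}$ gives (4.2).

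The same bound holds with $\Omega_U$ replaced by an iterated extension of copies of $\Omega_U$ and $\mathcal O_U$: project to the first nonzero graded piece. There is also a version on $U\times U$, with twice the constant. Indeed, a nonzero element of a tensor product of two spaces of sections has order at $(x,x')$ at most the sum of their maximal orders at $x$ and $x'$. This applies in particular when $x'=x$.

### Step 4. A series on a $\mathbb G_m$-bundle, and the degree of conormal sheaves

Fix $P\in\mathcal P$. Let $Z\to U\times U$ be the $\mathbb G_m$-bundle whose functions of weight $a$ are the sections of $\mathcal O(aP)\boxtimes\mathcal O(-aP)$. Consider the series on $Z$ given by
$$\hat R_k=\bigoplus_{|a|\le k}H^0(X,kH+aP)\otimes H^0(X,kH-aP).$$
Its line bundle is the pullback of $kH\boxtimes kH$.

Let $\mathcal E$ be the bundle on $U\times U$ of invariant one-forms on $Z$. It fits into an exact sequence
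$$0\to{\rm pr}_1^*\Omega_U\oplus{\rm pr}_2^*\Omega_U\to\mathcal E\to\mathcal O\to0.$$
The weights of $\hat R_k$ sum to zero. So ${\rm Wr}_k$ descends to a nonzero section on $U\times U$ of
$${\rm Sym}^{m_k}(\mathcal E^{\oplus\rho_k})\otimes(\rho_kkH\boxtimes\rho_kkH).\tag{4.3}$$
By uniqueness, $\mathbb G_m$ permutes the fibres of the top fibration of $\hat R$. Its conormal sheaf therefore descends to a subsheaf of $\mathcal E$.

**Claim.** *The conormal sheaf of the top fibration of $R^t$ has degree zero for small $t$. If $\hat R$ has width $\gg t$, the same holds for the conormal sheaf of its top fibration, restricted to a very general slice $U\times\{x'\}$ and saturated.*

We treat both cases together. Let $\mathcal F$ be $\Omega_U$ in the first case and $\mathcal E|_{U\times\{x'\}}$ in the second. Let $\mathcal N\subset\mathcal F$ be the sheaf in question, and put $N={\rm rk}\,\mathcal F$. We have $\mu_{\max}(\mathcal F)\le0$.

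Suppose $\deg\mathcal N<0$. Let $\mathcal N/\mathcal N'$ be the last Harder–Narasimhan quotient, of slope $-\mu$. Then
$$\mu\ge1/N,\qquad\mu_{\max}(\mathcal N')\le0,\qquad\mu_{\max}(\mathcal F/\mathcal N)\le-\deg\mathcal N\le N\mu.$$

At a very general point $q$ over this copy of $U$, choose coordinates whose differentials are adapted to $\mathcal N'\subset\mathcal N\subset\mathcal F$. Let $b_1,b_2,b_3$ be the degrees of a monomial in the variables belonging to $\mathcal N'$, $\mathcal N/\mathcal N'$ and $\mathcal F/\mathcal N$. Order monomials lexicographically by $(b_1+b_2+b_3,\ b_1+b_2,\ b_1)$. Let $B_i$ be the sum of the $b_i$ over a basis of the degree $k$ part of the series with independent initial forms.

The initial term of ${\rm Wr}_k$ is a nonzero section, defined outside codimension two on $X$, of
$${\rm Sym}^{B_1}(\mathcal N'^{\oplus\rho_k})\otimes{\rm Sym}^{B_2}((\mathcal N/\mathcal N')^{\oplus\rho_k})\otimes{\rm Sym}^{B_3}((\mathcal F/\mathcal N)^{\oplus\rho_k})\otimes\mathcal O(\rho_kkH).$$
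Taking slopes gives
$$0\le-\mu B_2+N\mu B_3+\rho_kk\,t\gamma(A).$$

Proposition 3.2(a) gives $B_3\le\rho_kk\epsilon_d$. Next apply Proposition 3.2(d) with $du\in\mathcal N\setminus\mathcal N'$ at $q$. We obtain a section $\sigma$ of some degree $m$ whose leading form is divisible by $(du)^a$, with $a\ge cm\epsilon_{d+1}$. So every multiple of $\sigma^l$ has $b_2\ge la$. By (3.2), $B_2\ge c\rho_kk\epsilon_{d+1}$ for $k\gg0$. Therefore
$$\mu(c\epsilon_{d+1}-N\epsilon_d)\le t\gamma(A).$$
This is impossible, since $\mu\ge1/N$ and $\epsilon_d,t\ll\epsilon_{d+1}$. The claim follows.

### Step 5. Comparison with the diagonal

At a point $q\in Z$, let ${\rm wt}_q$ be the monomial valuation that gives weight $2$ to coordinates from the first copy of $U$ and weight $1$ to the remaining coordinates. It does not depend on the choice of coordinates. We claim that for very general $q$,
$${\rm wt}_q\sigma\le{\rm ord}_q\sigma+Ckw\qquad(0\ne\sigma\in\hat R_k).\tag{4.4}$$

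Over the diagonal, $Z$ has a canonical section $Z_0\simeq U$. Let $p\in Z_0$ lie over $(x,x)$ with $x$ very general. We first prove (4.4) at $p$.

By (4.1), sections of $kH\pm aP$ have order at most $2kw$ at a very general point. Thus $\mathbb G_m$-homogeneous elements of $\hat R_k$ have order at most $4kw$ at $p$ and at $q$. A nonzero Laurent polynomial with exponents in $[-k,k]$ has order at most $2k$ at any point of $\mathbb G_m$. Hence ${\rm ord}_p\sigma\le2k+4kw\le3k$ for all nonzero $\sigma\in\hat R_k$. In particular, $m_k\le3k\rho_k$.

Let $j={\rm ord}_{Z_0}\sigma\le{\rm ord}_p\sigma$. The conormal bundle of $Z_0$ is an extension of $\mathcal O_U$ by $\Omega_U$. The leading term of $\sigma$ along $Z_0$ is a section of its $j$-th symmetric power twisted by $2kH$. By Step 3, this section has order at most $Ckw$ at $x$. Use the coordinates of the first copy of $U$ together with equations for $Z_0$. We find ${\rm wt}_p\sigma\le j+Ckw$. Consequently
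$$S_k({\rm wt}_p)\le S_k({\rm ord}_p)+C\rho_kkw.$$

By Step 3 again, the Wronskian (4.3) has order at most $C\rho_kkw$ at $(x,x)$. Its coefficients are derivatives of $D_k$ of order $m_k$, so it has order at least $S_k({\rm ord}_p)-m_k$ there. Hence
$$S_k({\rm ord}_p)\le S_k({\rm ord}_q)+C\rho_kkw.$$
Finally, semicontinuity of the weighted order of $D_k$ gives $S_k({\rm wt}_q)\le S_k({\rm wt}_p)$. Combining the three inequalities,
$$S_k({\rm wt}_q)-S_k({\rm ord}_q)\le C\rho_kkw.$$

The left side equals $\sum_{j\geq1}\dim\big(\{{\rm wt}_q\ge j\}/\{{\rm ord}_q\ge j\}\big)$, so it can only decrease on passing to a subspace of $\hat R_k$. Take $\sigma\in\hat R_m$ and $k=2lm$. On the subspace $\sigma^l\hat R_{k/2}$, the difference ${\rm wt}_q-{\rm ord}_q$ is at least $l({\rm wt}_q\sigma-{\rm ord}_q\sigma)$. Now (3.2) gives (4.4).

### Step 6. If $\hat R$ has width $\gg w$, then $P\cdot A^{n-1}=0$

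Take the top fibration of $\hat R$, with very general fibre $W$ and conormal sheaf $\mathcal N\subset\mathcal E$. Its number $\epsilon_{d+1}$ satisfies $\epsilon_{d+1}\gg w$.

First, $W$ is not $\mathbb G_m$-stable. By Proposition 3.2(a), some section has order $\gg kw$ along $W$. If $W$ were stable, its homogeneous components would too, contradicting the bound $4kw$. So the map $\mathcal N\to\mathcal O$ is nonzero.

Second, $\mathcal N\cap{\rm pr}_1^*\Omega_U=0$. Otherwise there is a local parameter $u$ on the base of the fibration with ${\rm wt}_qu\ge2$. The section in Proposition 3.2(d) then has ${\rm wt}_q\sigma\ge{\rm ord}_q\sigma+ck\epsilon_{d+1}$, contradicting (4.4).

Restrict to a very general slice $U\times\{x'\}$. There $\mathcal E=\mathcal E_P\oplus\mathcal O_U^n$, where
$$0\to\Omega_U\to\mathcal E_P\to\mathcal O_U\to0$$
is, up to sign, the Atiyah extension of $P$. The sheaf $\mathcal N$ injects into $\mathcal E/\Omega_U=\mathcal O_U^{n+1}$. By Step 4 it has degree zero. A general projection $\mathcal N\to\mathcal O_U^{{\rm rk}\,\mathcal N}$ is therefore an isomorphism in codimension one, by (H1). As $\mathcal N$ is reflexive, it is trivial.

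Since $H^0(U,\mathcal O_U)=\mathbb C$, some global section of $\mathcal N$ maps to $1\in\mathcal O_U$. This splits the Atiyah extension, so $\mathcal O_U(P)$ has a connection. It therefore has degree zero on complete curves in $U$. In particular $P\cdot A^{n-1}=0$.

### Step 7. Conclusion

Let $f:X\dashrightarrow Y$ be the top fibration of $R^t$. Let $V$ be its very general fibre, of dimension $d$, and put $e=n-d\ge1$ and $v_0=v(R^t|_V)$. Proposition 3.2(b) gives
$$cw^ev_0\le v(R^t)\le w^n.\tag{4.5}$$
If $d=0$, take $P=L_0$. If $d>0$, take $P=P_f$, which lies in $\mathcal P$ by Step 4. We may assume that $P$ is constant along the sequence. We show that $\hat R$ has width $\gg w$.

By (4.1), for $k\gg0$ all the divisors $kH/2+aP$ with $|a|\le k$ have nonzero sections. Hence
$$\dim\hat R_k\ge2k\,h^0(kH/2)^2\ge ck^{2n+1}w^{2e}v_0^2.\tag{4.6}$$
We claim that $Z$ has a fibration over a base of dimension $2e+1$ whose very general fibre $W$ satisfies
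$$\dim\hat R_k|_W\le Ck^{2d}v_0^2.\tag{4.7}$$

If $d=0$, take the identity map. Suppose $d>0$. Where $f$ is a smooth morphism, $P=-f^*K_Y$. So $Z$ is generically the pullback of a $\mathbb G_m$-bundle over $Y\times Y$, and the fibres of this map are products of two fibres of $f$.

A local generator $\omega$ of $K_Y$ trivialises $P$ generically on $V$. Using this trivialisation, let $T_k$ be the sum of the restrictions $H^0(kH+aP)|_V$ for $|a|\le k$. It suffices to show that $\dim T_k\le Ck^dv_0$.

Let $X_t$ be the model in (H4). Let $\pi:X'\to X_t$ be a resolution on which $f$ is a morphism, and regard $V$ as a smooth fibre in $X'$. The rational section $(f^*\omega)^{-1}$ defines a $\mathbb Q$-divisor $\Sigma\sim_{\mathbb Q}\pi^*P|_V$.

This divisor is effective. Indeed, on a local index-one cover of $P$, which is klt, a generator of $\mathcal O(-P)$ is a reflexive $e$-form. Such forms extend regularly to every resolution [GKKP, Thm. 1.4]. By generic smoothness, $f^*\omega$ does not vanish along a divisor dominating $Y$. So along every such divisor, the generator is a regular multiple of $f^*\omega$. This says that $\Sigma\ge0$.

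It follows that $T_k\subset H^0(V,k(\pi^*H|_V+\Sigma))$. Since $H-P$ is big and $V$ is very general,
$${\rm vol}(\pi^*H|_V+\Sigma)\le2^d(\pi^*H)^d\cdot V=2^dd!\,v_0.$$
The last equality is the formula for the restricted volume of a nef and big divisor [ELMNP, Cor. 2.17]. This proves (4.7).

Apply Lemma 3.1 to powers of the maximal ideal, using (4.6) and (4.7). It shows that $\hat R$ has width at least $cw^{2e/(2e+1)}$. This is $\gg w$ because $w\to0$. Step 6 now gives $P\cdot A^{n-1}=0$.

Since $L_0\cdot A^{n-1}>0$, we must have $d>0$, and conclusion 1 holds. By (4.5), $v_0\le Cw^d\to0$, which is conclusion 2. Proposition 3.2(a) gives a section of $kH$ with order at least $kw/3$ along $V$. As $w\gg t$, this is conclusion 3. ∎

## 5. Strictly nef divisors

**Theorem 5.1.** *Let $L$ be a strictly nef Cartier divisor on a projective variety $X_0$, and let $\tilde X\to X_0$ be a resolution. Then $K_{\tilde X}+sL$ is big for large $s$.*

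*Proof.* We omit pullbacks from the notation and argue by induction on $n=\dim X_0$. The case $n=1$ is clear.

Let $X^c\to X_0$ be the relative canonical model of $\tilde X$ [BCHM]. Each $K_{X^c}$-negative extremal ray contains a curve of anticanonical degree at most $2n$. Such a curve is not contracted in $X_0$, because $K_{X^c}$ is relatively ample. Thus $K_{X^c}+2nL$ is nef, and
$$M=K_{X^c}+(2n+1)L$$
is strictly nef. As $X^c$ has canonical singularities, it suffices to prove that $M$ is big.

Suppose not. Let $X\to X^c$ be a small $\mathbb Q$-factorialisation. Let $\nu$ be the numerical dimension of $M$, so $0<\nu<n$, and put $\gamma=M^\nu A^{n-\nu-1}$. We check the hypotheses of Theorem 4.1 for $M$.

Suppose $D$ is a prime divisor with $\gamma(D)=0$. It is birational to its image in $X^c$, on which $M$ is strictly nef. By induction, $K_{\bar D}+sM$ is big on the normalisation $\bar D$ for large $s$. The different in the adjunction formula is effective, and $M-K_X$ is nef. So $(D+(s+1)M)|_{\bar D}$ is big.

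Let $\mu\le\nu-1$ be the numerical dimension of $M|_D$, and put $Q(\alpha,\beta)=\alpha\cdot\beta\cdot M^\mu A^{n-2-\mu}$. Then $Q(D,M)=0$, and bigness on $D$ gives $Q(D,D)>0$. Also $Q(M,M)\ge0$ and $Q(M,A)>0$. Hence $Q$ is positive definite on the plane spanned by $D$ and $M+\eta A$, for small $\eta>0$. This contradicts the Hodge index theorem. So (H1) holds.

Hypothesis (H2) follows from (H1), Zariski decomposition and Lemma 2.1(b). For (H3), apply Lemma 2.2(a) to a general boundary $\Delta\equiv(2n+1)L+\eta A$ and let $\eta\to0$. Hypothesis (H4) holds on $X$ itself.

Let $f_t$ and $V=V_t$ be given by Theorem 4.1. The foliation defined by $f_t$ has canonical divisor $K_X+P_{f_t}$. By adjunction for algebraically integrable foliations [AD, §3], its restriction to the normalised general leaf $\bar V$ is $\mathbb Q$-linearly equivalent to $K_{\bar V}$ plus an effective divisor. By induction, $(K_X+P_{f_t}+sM)|_{\bar V}$ is therefore big for large $s$.

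Now $K_X+P_{f_t}\preceq M$ and $V$ is very general, so $M|_V$ is big. If $mM$ is Cartier, the restricted volume formula gives
$$d!\,v(R^t|_V)=(M+tA)^d\cdot V\ge M^d\cdot V\ge m^{-d}.$$
This contradicts conclusion 2 of Theorem 4.1. ∎

**Proof of Theorem C.** Put $t_0=2n$, or $t_0=n+1$ in the smooth case. By the cone theorem, $K_X+\Delta+t_0L$ is nef. By Theorem 5.1, $K_X+\Delta+sL$ is big for large $s$. So $K_X+\Delta+tL$ is big and strictly nef for every $t>t_0$. For rational $t$ it is semiample by the basepoint-free theorem, and hence ample. Real values of $t$ follow by convexity. ∎

## 6. Numerical nonvanishing

In this section a class is called *effective* if it contains an effective $\mathbb Q$-divisor.

Call a normal projective $\mathbb Q$-factorial variety $X$ *of CY type* if there are a resolution $\pi:\tilde X\to X$ and an snc $\mathbb Q$-divisor $B$ with coefficients less than $1$, such that $\pi_*B\ge0$ and $-(K_{\tilde X}+B)$ is nef. Equivalently, $X$ underlies a generalised klt Calabi–Yau pair. Then $-K_X$ is psef.

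If $X\dashrightarrow X'$ is a birational contraction to a $\mathbb Q$-factorial projective variety, then $X'$ is of CY type: take the crepant pullback of $B$ to a common resolution. By the negativity lemma, all such $X'$ are $\varepsilon$-lc for one fixed $\varepsilon>0$. By the generalised canonical bundle formula [Fil], the base of a Mori fibre space of CY type is again of CY type.

**Lemma 6.1.** *Let $X$ be of CY type, and fix a bounded subset of $N^1(X)_{\mathbb R}$. There is a rational $0<\eta<1$ with the following property. For every effective $\mathbb Q$-divisor $G$ with class in that subset and every ample $\mathbb Q$-divisor $A'$, there is an effective $\Delta_0\equiv-K_X+A'$ with $(X,\Delta_0+\eta G)$ klt.*

*Consequently, if $\alpha$ is a psef $\mathbb Q$-divisor, then $-\lambda K_X+\theta\alpha+A'$ is represented by a klt boundary for rational $0\le\lambda\le1$ and small rational $\theta\ge0$. The bound on $\theta$ is independent of $A'$.*

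*Proof.* The multiplicities of $\pi^*G$ are bounded, so $(\tilde X,B+\eta\pi^*G)$ is sub-klt for a uniform $\eta$. The divisor $-(K_{\tilde X}+B)+\pi^*A'$ is nef and big. It is therefore $\mathbb Q$-linearly equivalent to some $\Theta\ge0$ whose addition keeps this pair sub-klt. Put $\Delta_0=\pi_*(B+\Theta)$. For the last assertion, represent $\alpha$ plus a small ample class by an effective $G$, and use $\lambda\Delta_0+\theta G$ plus a general ample divisor. ∎

Call $(X,\gamma)$ *admissible* if $X$ is of CY type, $\gamma$ is a rational movable class (possibly zero), and every psef $\mathbb Q$-divisor $\beta$ with $\gamma(\beta)=0$ satisfies $\beta\preceq-K_X$.

**Proposition 6.2.** *If $(X,\gamma)$ is admissible, $K_X\not\equiv0$ and $\gamma(K_X)=0$, then $\gamma(D)=0$ for some prime divisor $D$.*

*Proof.* This is clear for curves. Let $n\ge2$, put $L=-K_X$, and suppose that (H1) holds.

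Hypothesis (H2) is admissibility. For (H3), apply Lemma 2.2(a) to klt boundaries in the class $L+tA$ and let $t\to0$. For (H4), Lemma 6.1 lets us run an $(L+tA)$-MMP. It contracts no divisor, because $L\in\overline{\rm Mob}(X)$ by (H1).

Take $f_t,V_t,G_t$ from Theorem 4.1. By Lemma 6.1, there are klt boundaries
$$\Delta_t=(1-\eta)\Delta_0+\eta G_t\equiv L+tA$$
with $\eta$ independent of $t$. Since $K_X+\Delta_t\equiv tA$, Lemma 2.2(b) and conclusion 1 give
$$\eta\,{\rm ord}_{V_t}G_t\le(tA+P_{f_t})\cdot A^{n-1}=tA^n.$$
This contradicts conclusion 3. ∎

**Theorem 6.3.** *If $(X,\gamma)$ is admissible, then every psef $\mathbb Q$-divisor of $\gamma$-degree zero has effective class.*

*Proof.* We use induction on $\dim X$. If $K_X\equiv0$, admissibility forces the class to be zero. So assume $K_X\not\equiv0$.

**Claim.** *Let $\beta$ be a $\mathbb Q$-divisor such that $\beta+sK_X$ is psef for some $s\in\mathbb R$. Let $\tau$ be the largest such $s$, and put $\alpha=\beta+\tau K_X$. Then $\tau\in\mathbb Q$. If $\gamma(\alpha)=0$, then $\alpha$ is effective.*

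*Rationality.* Take a rational $s>\tau$, and a small ample $A'$ such that $\beta+sK_X+A'$ is not psef. The divisor $\beta+sK_X$ is a psef $\mathbb Q$-divisor plus a positive multiple of $K_X$. So Lemma 6.1 gives a klt boundary $\Delta$ with
$$K_X+\Delta\equiv\theta(\beta+sK_X+A')$$
for small $\theta>0$. Its MMP gives a birational contraction $X\dashrightarrow X'$ and a Mori fibre space $X'\to Y$. Denote pushforwards by primes.

For a covering curve $\Gamma$ of a general fibre $\Phi$,
$$(\beta'+sK_{X'})\cdot\Gamma<0\le(\beta'+\tau K_{X'})\cdot\Gamma.$$
Thus $\Phi$ is an $\varepsilon$-lc Fano variety. These form a bounded family [Bir]. We may therefore take $\Gamma$ to be a complete intersection in $\Phi$, contained in $X'_{\rm reg}$, with $0<-K_{X'}\cdot\Gamma\le C$ for a constant independent of $s$. The ratio
$$\frac{\beta'\cdot\Gamma}{-K_{X'}\cdot\Gamma}\in[\tau,s)$$
has bounded denominator. For $s$ close to $\tau$, it equals $\tau$. So $\tau$ is rational and $\alpha'\equiv_Y0$.

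*Descent of $\alpha$.* Let $X''\to X'$ extract exactly those prime divisors of $X$ that are exceptional over $X'$ and do not dominate $Y$. This is possible, because they have log discrepancy at most $1$ for the boundary on $X'$ constructed in Lemma 6.1.

The variety $X''$ is of CY type and agrees with $X'$ over the generic point of $Y$. So $-K_{X''}\equiv_YA''+G$ with $A''$ ample and $G\ge0$. Apply Lemma 6.1 with $\Delta_0\equiv-K_{X''}+\eta A''/2$. The boundary $(1-\eta)\Delta_0+\eta G$ shows that $X''$ is of Fano type over $Y$.

Run an $\alpha''$-MMP over $Y$. It ends with a divisor pulled back from a birational model $Y_1$ of $Y$. Then run a $K$-MMP over $Y_1$. We obtain a Mori fibre space $g:X_2\to Y_2$ such that the transform of $\alpha$ is $g^*\alpha_2$, with $\alpha_2$ psef.

Let $p:\tilde X\to X$ and $q:\tilde X\to X_2$ be a common resolution of all the models. We assert that
$$\alpha\equiv p_*q^*g^*\alpha_2+E,\qquad E\ge0.\tag{6.1}$$
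By the negativity lemma, the pullback of $\alpha''$ exceeds $q^*g^*\alpha_2$. So it suffices to compare the pullbacks of $\alpha$ and $\alpha''$ along the prime divisors of $X$. They agree except along those contracted by $X\dashrightarrow X''$, and these dominate $Y$. On a very general fibre of $\tilde X\to Y$, the difference of the two pullbacks is psef and exceptional over $\Phi$. It is therefore effective on that fibre. This proves (6.1).

*Descent of admissibility.* Put $\gamma_2=\gamma\circ p_*q^*g^*$. This is a rational movable class on $Y_2$, and $Y_2$ is of CY type. Let $\xi$ be a psef $\mathbb Q$-divisor with $\gamma_2(\xi)=0$. By admissibility of $X$ and pushforward, $-K_{X_2}-ag^*\xi$ is psef for some rational $a>0$.

Fix a small $\theta>0$. For any ample $\mathbb Q$-divisor $A_2$ on $Y_2$, write
$$-K_{X_2}+g^*(A_2-\theta a\xi)=-(1-\theta-\delta)K_{X_2}+\theta(-K_{X_2}-ag^*\xi)+(g^*A_2-\delta K_{X_2}).$$
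The last term is ample for small $\delta>0$. By Lemma 6.1, there is a klt boundary $\Delta_2$ with $K_{X_2}+\Delta_2\equiv g^*(A_2-\theta a\xi)$.

As $g$ is an extremal contraction, $K_{X_2}+\Delta_2$ is $\mathbb Q$-linearly a pullback. Ambro's formula [Amb, Thm. 0.2] writes it as the pullback of $K_{Y_2}$ plus an effective divisor. So $-K_{Y_2}-\theta a\xi+A_2$ is effective. Letting $A_2\to0$ gives $\xi\preceq-K_{Y_2}$. Thus $(Y_2,\gamma_2)$ is admissible.

If $\gamma(\alpha)=0$, then (6.1) gives $\gamma_2(\alpha_2)=0$. By induction $\alpha_2$ is effective, and hence so is $\alpha$. This proves the claim.

Now let $\beta$ be psef with $\gamma(\beta)=0$. Then $\beta=\alpha+\tau(-K_X)$ with $\tau\ge0$. Both summands are psef, so both have degree zero, and $\alpha$ is effective by the claim. If $\tau=0$ we are done.

Otherwise $\gamma(K_X)=0$, and it remains to show that $-K_X$ is effective. Proposition 6.2 gives a prime divisor $D$ with $\gamma(D)=0$. By admissibility, the claim applies to $-D$. It gives an effective class $-D+\tau'K_X$ with $\tau'\in\mathbb Q$. So $\tau'K_X$ is effective and nonzero. Since $-K_X$ is psef, $\tau'<0$. Hence $-K_X$ is effective. ∎

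**Proof of Theorem B.** We may pass to a small $\mathbb Q$-factorialisation, since numerically trivial divisors descend by the relative basepoint-free theorem. Then $X$ is of CY type. If $L$ is big, apply Theorem 6.3 with $\gamma=0$.

Otherwise, let $\nu$ be the numerical dimension of $L$ and put $\gamma=L^\nu A^{n-\nu-1}$. Then $\gamma(\beta)=0$. We use induction on the Picard number.

Suppose every prime divisor $D$ with $\gamma(D)=0$ satisfies $D\preceq L$. By Zariski decomposition and Lemma 2.1(b), every psef class of degree zero is then $\preceq L\preceq-K_X$. So Theorem 6.3 applies.

Suppose instead that some prime divisor $D$ has $\gamma(D)=0$ and $D\not\preceq L$. Choose $\eta>0$ with $(X,\Delta+\eta D)$ klt. Choose $m$ with $mL$ Cartier, and an integer $s>2nm+1$. For rational $\delta>0$, run the MMP for the big divisor
$$K_X+\Delta+\eta D+\delta A+sL=\eta D+\delta A+(s-1)L.$$
Every step is $L$-trivial, by the bound $2n$ on lengths of extremal rays for the klt pair obtained by omitting $sL$. So $L$ stays nef and $mL$ stays Cartier.

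If no divisor were contracted for any $\delta$, then $\eta D+(s-1)L$ would lie in $\overline{\rm Mob}(X)$. Lemma 2.1(b) would give $D\preceq L$, a contradiction. So one of these programs $\varphi:X\dashrightarrow X'$ contracts a divisor. It contracts only $D$, because the divisor being run is $\eta D$ plus an ample divisor.

The pair $(X',\Delta')$ is crepant to $(X,\Delta)$, has nef anticanonical divisor $L'$, and has smaller Picard number. By induction, $\beta'=\varphi_*\beta$ is effective. Write $\beta=\varphi^*\beta'+bD$. If $b<0$, then $D\preceq\varphi^*\beta'\preceq\varphi^*L'=L$, a contradiction. So $b\ge0$, and $\beta$ is effective. ∎

## 7. Proof of Theorem A

As in [Mü], we obtain sections on $X$ from invariant sections on a rationally connected fibre.

**Lemma 7.1.** *Let $F$ be a rationally connected projective manifold with $-K_F$ nef, and let $T\subset{\rm Aut}(F)$ be an algebraic torus. Then $H^0(F,-mK_F)^T\ne0$ for some $m>0$, for the natural linearisation.*

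*Proof.* On a rationally connected manifold, numerical and $\mathbb Q$-linear equivalence agree. So the case $T=1$ follows from Theorem B.

In general, let $\Pi$ be the set of all $\chi/m$, where $\chi$ is a $T$-weight of $H^0(F,-mK_F)$. This set is bounded and closed under rational convex combinations. We must show that $0\in\Pi$.

Let $\lambda$ be a one-parameter subgroup of $T$. Its source is the component of its fixed locus along which all tangent weights are nonnegative. Let $\mu$ be the $\lambda$-weight of $-K_F$ there. The source contains a $T$-fixed point, with tangent weights $\chi_i$, and
$$\mu=\sum_i|\langle\chi_i,\lambda\rangle|\ge c\|\lambda\|.$$
Here $c>0$ is independent of $\lambda$, because the $\chi_i$ span the character space and only finitely many lists $(\chi_i)$ occur.

Form the bundle $\mathcal X=(F\times(\mathbb C^{r+1}\setminus0))/\mathbb G_m\to\mathbb P^r$ using $\lambda$. Let $h$ be the pullback of the hyperplane class. A linearised line bundle $M$ on $F$ induces a line bundle $M_{\mathcal X}$, and
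$$H^0(\mathcal X,M_{\mathcal X}+jh)=\bigoplus_aH^0(F,M)_a\otimes H^0(\mathbb P^r,\mathcal O(j+a)),\tag{7.1}$$
where the subscript $a$ denotes the $\lambda$-weight.

Let $A$ be ample and linearised on $F$. The normalised weights of sections of multiples of $-K_F+\eta A$ are bounded uniformly for $0<\eta\le1$. By (7.1), letting $\eta\to0$, the class $(-K_F)_{\mathcal X}+j_0h$ is nef for some $j_0$ independent of $r$. Hence $-K_{\mathcal X}=(-K_F)_{\mathcal X}+(r+1)h$ is nef for large $r$.

A multiple of $-K_F+\eta A$ has an eigensection that does not vanish on the source. Its normalised weight is $\mu+O(\eta)$. So $\beta=(-K_F)_{\mathcal X}-\mu h$ is psef by (7.1). Clearly $\beta\preceq-K_{\mathcal X}$.

The manifold $\mathcal X$ is rationally connected, so Theorem B gives a nonzero section of a multiple of $\beta$. By (7.1), some $\chi\in\Pi$ satisfies $\langle\chi,\lambda\rangle\ge\mu\ge c\|\lambda\|$. By continuity, $\sup_\Pi\langle\cdot,\lambda\rangle\ge c\|\lambda\|$ for all real $\lambda$. Thus $0$ is interior to the convex hull of $\Pi$, and therefore $0\in\Pi$. ∎

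Now let $X$ be a compact Kähler manifold with $-K_X$ nef. We use the structure theorem, proved in [CH] for projective $X$ and in [MWWZ] in general. It states that
$$X\simeq(\tilde Y\times F)/\pi_1(Y),$$
where $Y$ is a compact Kähler manifold with $c_1(Y)=0$ and universal cover $\tilde Y$, the manifold $F$ is projective and rationally connected, and $\pi_1(Y)$ acts on $F$ through a homomorphism to ${\rm Aut}(F)$. The bundle $-K_F$ is nef by restriction. By [Bea], $K_Y$ is torsion and $\pi_1(Y)$ is virtually abelian.

The monodromy preserves the restriction to $F$ of a Kähler class of $X$. By the Fujiki–Lieberman theorem, a subgroup of finite index maps into ${\rm Aut}^0(F)$. This group is linear, because $H^1(F,\mathcal O_F)=0$. After a finite étale cover of $Y$, we may thus assume that the Zariski closure of the monodromy is connected and commutative. It is then the product of a torus $T$ and a unipotent group.

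By Lemma 7.1, $H^0(F,-mK_F)^T\ne0$ for some $m>0$. The unipotent factor fixes a nonzero vector in this space. That vector defines a nonzero section of $-mK_{X/Y}$ on the étale cover. Since $K_Y$ is torsion, a power of it is a pluri-anticanonical section of the cover. Its norm is a nonzero pluri-anticanonical section of $X$. ∎
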